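\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

{\theoremstyle{definition}\newtheorem{defi}{Definition}[section]}
{\theoremstyle{plain}\newtheorem{thm}[defi]{Theorem}}
{\theoremstyle{plain}\newtheorem{cor}[defi]{Corollary}}
{\theoremstyle{plain}\newtheorem{prop}[defi]{Proposition}}
{\theoremstyle{plain}\newtheorem{lem}[defi]{Lemma}}
{\theoremstyle{definition}\newtheorem{remark}[defi]{Remark}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\E}{\mathcal E}
\newcommand{\Lie}{\mathscr L}
\newcommand{\KKR}{\mathrm{KKR}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\ph}{\operatorname{ph}}
\newcommand{\sign}{\operatorname{sign}}
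\newcommand{\sym}{\operatorname{sym}}
\newcommand{\hot}{\mathbin{\hat\otimes}}

\title{Real K-multiplicities, torus actions\\ and positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let a torus of dimension $r$ act effectively on the fibers of a bundle of closed spin manifolds. We associate with the action a Real K-multiplicity, coming from a family of Dirac operators parametrized by the Lie algebra. We deduce that the KO-index of the Dirac family is divisible by $\eta^r$, and therefore vanishes when $r\geq 3$. Two consequences follow. Every closed simply connected manifold of dimension at least $5$ on which a compact Lie group of dimension at least $3$ acts effectively has a metric of positive scalar curvature. The largest degree of symmetry of a homotopy sphere which does not bound a spin manifold is $1$ in dimension $8k+1$ and $2$ in dimension $8k+2$, for every $k\geq 1$.
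\end{abstract}

\tableofcontents

\section{Introduction}

Atiyah's lectures on transversally elliptic operators \cite{At74} showed that an equivariant index is best studied one irreducible representation at a time. Julg \cite{Julg} placed this theory in K-homology, and Berline and Vergne \cite{BV} computed the resulting distribution in equivariant cohomology. Baldare \cite{Ba1,Ba2} extended it to families over a base $B$. The multiplicity of a representation is then a class in $\mathrm K(B)$, which he calls the \emph{K-multiplicity}. Such a class may carry torsion, which no character formula can see. For elliptic operators, torsion is the reason why Atiyah and Singer needed families in order to compute mod $2$ indices \cite{AS}. In this paper we use a Real K-multiplicity to determine how much symmetry a manifold with non-zero mod $2$ Dirac index can have.

\medskip

All manifolds and actions are smooth. Let $M$ be a closed connected spin manifold of dimension $n$. Its Dirac operator has an index
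$$\alpha(M)\in \KO_n=\KO^{-n}(\mathrm{pt}).$$
When $4$ divides $n$, this is the $\hat A$-genus up to a factor. When $n\equiv 1,2 \pmod 8$, it is an element of $\Z/2$. In the other dimensions $\KO_n=0$. The invariant vanishes if $M$ has a metric of positive scalar curvature \cite{Hitchin}. It is non-zero on half of the homotopy spheres of dimension $8k+1$ and $8k+2$, $k\geq 1$, namely on those which do not bound spin manifolds \cite{ABP,Hitchin}. The \emph{degree of symmetry} $\sym(M)$ is the largest dimension of a compact Lie group acting effectively on $M$.

Atiyah and Hirzebruch \cite{AH} proved that $\hat A(M)\neq 0$ forces $\sym(M)=0$. Their theorem was extended to higher $\hat A$-genera in \cite{BH}, and to families in complex K-theory in \cite{LMZ}. The mod $2$ part of $\alpha$ behaves differently. Lawson and Yau \cite{LY} showed that an effective action of a connected non-abelian compact group produces a metric of positive scalar curvature. So if $\alpha(M)\ne0$ the only connected compact groups that act effectively are tori, and for a homotopy sphere this gives $\sym(M)\leq (n+1)/2$. Circle actions on such spheres do exist \cite{Bredon,Schultz,Joseph}. Ono \cite{Ono} showed that they must lift to the spin structure, and Wiemeler \cite{Wi1} gave a geometric proof of this by constructing metrics of positive scalar curvature. As far as I know, no bound on the dimension of the torus independent of $n$ was known, even for homotopy spheres.

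\medskip

We work with a bundle $p:M\to B$ of closed connected spin manifolds of dimension $n$. A torus $T$ of dimension $r\geq1$ acts trivially on $B$ and effectively on each fiber. We allow coefficients in a Galois covering of $M$ with group $\Gamma$, provided that the image of $\pi_1(T)$ in $\Gamma$ is finite. The Dirac family has a class $[D]$ in the Real Kasparov group $\KKR_n(C(M),C(B)\otimes C^*\Gamma)$. Let $\varpi:M\to M/T$ be the orbit map. Let $\eta$ be the generator of $\KO_1=\Z/2$, and recall that $\eta^2\ne0$ and $\eta^3=0$.

\begin{thm}\label{thm:A}
There is a class $\tau\in\KKR_{n-r}(C(M/T),C(B)\otimes C^*\Gamma)$ such that
$$\varpi_*[D]=\eta^r\,\tau .$$
In particular $2\,\varpi_*[D]=0$, and $\varpi_*[D]=0$ as soon as $r\geq 3$.
\end{thm}

Nothing is assumed about the isotropy groups. Taking $r=1$ recovers the Atiyah--Hirzebruch theorem. The cases $r=2$ and $r=3$ give the following optimal bounds.

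\begin{thm}\label{thm:B}
Let $M$ be a closed connected spin manifold of dimension $n$ with $\alpha(M)\neq0$. Then
$$\sym(M)\leq 1\ \text{ if } n\equiv 1 \pmod 8,\qquad \sym(M)\leq 2\ \text{ if } n\equiv 2 \pmod 8 .$$
For every $k\geq1$, these bounds are attained by homotopy spheres of dimension $8k+1$ and $8k+2$.
\end{thm}

Combining Theorem \ref{thm:A} with the work of Gromov--Lawson, Stolz and Jung, we obtain an abelian counterpart of the Lawson--Yau theorem.

\begin{thm}\label{thm:C}
A closed connected manifold $M$ of dimension $n\geq5$ has a metric of positive scalar curvature in each of the following cases.
\begin{enumerate}
\item $M$ is simply connected and $\sym(M)\geq3$.
\item $M$ is spin, $\pi_1(M)$ is torsion-free, and a torus $T$ of dimension $3$ acts effectively on $M$ in such a way that $\pi_1(T)\to\pi_1(M)$ is trivial.
\end{enumerate}
\end{thm}

By Theorem \ref{thm:B}, the number $3$ cannot be lowered. The last condition in the second case holds if the action has a fixed point, or if $\pi_1(M)$ has trivial center. No form of the Baum--Connes conjecture is needed, because Theorem \ref{thm:A} holds in the K-homology of the orbit space. For fundamental groups with torsion we prove that the Rosenberg index vanishes (Corollary \ref{cor:index}), but we do not prove in general that a metric exists.

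\medskip

The proof of Theorem \ref{thm:A} uses the operators $D_X=D+i\,c(X_M)$, where $X_M$ is the vector field generated by an element $X$ of the Lie algebra $\ft$. On symbols, this is the deformation along the orbits used in \cite{At74}. Witten \cite{Witten} used the ray $D_{tX}$, $t\to\infty$, to reprove the Atiyah--Hirzebruch theorem; see also \cite{Taubes,LMZ}. Dirac families over a whole Lie algebra occur in \cite{FHT}. Here we show that on invariant spinors $D_X$ is invertible for large $X$, uniformly in all directions, including the singular ones. Complex conjugation exchanges $D_X$ and $D_{-X}$. Hence the K-multiplicity of the trivial representation is a compactly supported class in the Real K-theory \cite{At66} of $B\times\ft$, for the involution $X\mapsto -X$. Under Bott periodicity, restriction to $X=0$ is multiplication by $\eta^r$.

For a free action, $\tau$ is the Dirac class of $M/T$. In general its index obstructs \emph{invariant} metrics of positive scalar curvature. Obstructions of this kind were found for free actions in \cite{BB}, and for circle actions in \cite{Lott,Wi2}.

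\medskip

The plan is the following. Section \ref{sec:mult} contains the main estimate and the construction of $\tau$. Section \ref{sec:prop} establishes the properties of this class, among them Theorem \ref{thm:A}. In Section \ref{sec:appl} we prove the bounds of Theorem \ref{thm:B}, and Theorem \ref{thm:C}. The homotopy spheres are constructed in Section \ref{sec:sharp}. The classical results on Real K-theory and on scalar curvature that we use are stated in Appendix \ref{app}.

\section{The Real K-multiplicity of a Dirac family}\label{sec:mult}

In this section we study the operators $D_X$ and define the multiplicity of the trivial representation in their index.

\subsection{Some preliminary results}\label{sec:prelim}

Our $C^*$-algebras and Hilbert modules are Real, that is, complex and equipped with a conjugation. For a compact space $Z$, the algebra $C(Z)$ has the usual conjugation. The conjugation of the maximal group algebra $C^*\Gamma$ fixes the elements of $\Gamma$. We write $\Cl_n$ for the real Clifford algebra of $\R^n$, with $v^2=-|v|^2$.

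Throughout Sections \ref{sec:mult} and \ref{sec:prop} we fix the following data.
\begin{itemize}
\item A fiber bundle $p:M\to B$ with closed connected fibers $M_b$ of dimension $n$, over a compact connected manifold $B$ which may have a boundary.
\item A spin structure on the vertical tangent bundle $T^VM$.
\item An action on $M$ of a torus $T$ of dimension $r\geq 1$, which preserves each fiber and is effective on it. We choose an orientation and a scalar product on $\ft$.
\item A connected Galois covering $\widetilde M\to M$ with group $\Gamma$, such that the homomorphism $\pi_1(T)\to\pi_1(M)\to\Gamma$ defined by an orbit has finite image.
\end{itemize}
We put $A=C(B)\otimes C^*\Gamma$. Theorems \ref{thm:B} and \ref{thm:C} use only the case where $B$ is a point and $\Gamma$ is trivial. The Hilbert modules below are then Hilbert spaces.

Choose a $T$-invariant metric on $T^VM$, and let $P\to M$ be the principal $\mathrm{Spin}(n)$-bundle.

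\begin{lem}\label{lem:lift}
A finite covering group of $T$ acts on $P$ and on $\widetilde M$, covering the action on $M$ and commuting with $\mathrm{Spin}(n)$ and $\Gamma$.
\end{lem}

\begin{proof}
The torus acts on $M$ and on the oriented orthonormal frame bundle of $T^VM$. These spaces are covered by $\widetilde M$ and $P$. Lifting the generating vector fields gives actions of the vector group $\ft$ which commute with $\Gamma$ and $\mathrm{Spin}(n)$. The lattice $\pi_1(T)\subset\ft$ acts on $P$ through $\{\pm1\}$, and on $\widetilde M$ through its image in $\Gamma$. So a sublattice of finite index acts trivially on both.
\end{proof}

From now on $T$ denotes this covering group. The change affects neither $\ft$ nor $M/T$. Consider the graded bundle of Hilbert $C^*\Gamma$-modules
$$S=\big(P\times_{\mathrm{Spin}(n)}\Cl_n\big)\otimes_\R\big(\widetilde M\times_\Gamma C^*\Gamma\big).$$
It has a conjugation, a right action of $\Cl_n$, and a skew-adjoint left Clifford multiplication $c$ by $T^VM$. It also has a connection $\nabla$ along the fibers, built from the Levi-Civita connection and the flat connection of the second factor. Let $\E$ be the completion of the smooth sections of $S$ for the $A$-valued scalar product
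$$\langle u,v\rangle(b)=\int_{M_b}\langle u(m),v(m)\rangle\,dm .$$
In a local orthonormal frame $(e_j)$ of $T^VM$, the Dirac family is $D=\sum_jc(e_j)\nabla_{e_j}$. It is odd, and it commutes with $T$, with $\Cl_n$ and with the conjugation. Its closure is a regular selfadjoint operator on $\E$ with compact resolvent \cite{MF,Ebert}. It therefore defines a class
$$[D]\in\KKR_n(C(M),A).$$
If $\kappa$ denotes the scalar curvature of the fibers, the Lichnerowicz formula \cite{LM} reads
\begin{equation}\label{eq:lich}
D^2=\nabla^*\nabla+\kappa/4 .
\end{equation}

For $X\in\ft$, let $X_M(m)=\frac{d}{dt}\big|_{t=0}\exp(tX)\cdot m$. This is a Killing field on each fiber. Let $\Lie_X$ be the Lie derivative on sections of $S$. It is given by Kosmann's formula \cite{Kosmann}
\begin{equation}\label{eq:kosmann}
\Lie_X=\nabla_{X_M}-\mu(X),\qquad \mu(X)=\frac14\sum_jc(e_j)\,c(\nabla_{e_j}X_M).
\end{equation}
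This is the spinor form of the identity $[X_M,W]=\nabla_{X_M}W-\nabla_WX_M$, since $[\mu(X),c(W)]=c(\nabla_WX_M)$. The flat factor adds no term, because $\ft$ acts on it by parallel transport.

For a weight $\lambda\in\ft^*$ of $T$, let $\E_\lambda$ be the submodule on which $\Lie_X=i\lambda(X)$. The module $\E$ is the orthogonal Hilbert sum of the $\E_\lambda$, and the conjugation exchanges $\E_\lambda$ and $\E_{-\lambda}$. For a set $\Lambda$ of weights, put $\E_\Lambda=\bigoplus_{\lambda\in\Lambda}\E_\lambda$. This is a complemented submodule, stable under $C(M/T)$ and $\Cl_n$.

\subsection{The deformed operators}

For $X\in\ft$, define
$$D_X=D+i\,c(X_M),\qquad \nabla^X=\nabla-i\,X_M^\flat ,$$
where $X_M^\flat$ is the vertical $1$-form dual to $X_M$. The operator $D_X$ is a bounded selfadjoint odd perturbation of $D$. It commutes with $\Cl_n$, and also with $T$ because $T$ is abelian. The conjugation takes $D_X$ to $D_{-X}$.

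Note that $D_X$ is the Dirac operator of the connection $\nabla^{-X}$. We compare its square with the Laplacian of the \emph{opposite} connection $\nabla^X$.

\begin{prop}\label{prop:weitz}
On smooth sections of $S$ we have
$$D_X^2=(\nabla^X)^*\nabla^X+\frac\kappa4-4i\,\Lie_X .$$
\end{prop}

\begin{proof}
The Clifford relations give $D\,c(X_M)+c(X_M)D=4\mu(X)-2\nabla_{X_M}$. Hence
$$D_X^2=D^2+4i\mu(X)-2i\nabla_{X_M}+|X_M|^2 .$$
A Killing field has zero divergence, so
$$(\nabla^X)^*\nabla^X=\nabla^*\nabla+2i\nabla_{X_M}+|X_M|^2 .$$
Subtract the second identity from the first, and use \eqref{eq:lich} and \eqref{eq:kosmann}.
\end{proof}

The next estimate is the main step. Inequalities between scalar products are understood in the $C^*$-algebra $A$.

\begin{prop}\label{prop:estimate}
There is a constant $\delta>0$ with the following property. Let $X\in\ft$, and let $u$ be a finite sum of smooth sections whose weights $\lambda$ satisfy $\lambda(X)\geq0$. Then
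$$\langle D_Xu,D_Xu\rangle+\langle u,u\rangle\ \geq\ \delta\,|X|\,\langle u,u\rangle .$$
\end{prop}

\begin{proof}
For $|X|\leq1$ any $\delta\leq1$ will do. So let $X=tY$ with $|Y|=1$ and $t\geq1$. The letter $C$ will denote constants independent of $t$, $Y$ and $u$. Put
$$Q=\langle\nabla^Xu,\nabla^Xu\rangle+\langle u,u\rangle,\qquad H=\langle u,-i\Lie_Yu\rangle .$$
Distinct weight spaces are orthogonal, so the hypothesis gives $H\geq0$. By Proposition \ref{prop:weitz},
$$\langle D_Xu,D_Xu\rangle=\langle\nabla^Xu,\nabla^Xu\rangle+\tfrac14\langle u,\kappa u\rangle+4tH .$$
Since $t\geq1$ and $\kappa$ is bounded, we get
\begin{equation}\label{eq:QH}
Q+H\leq C\big(\langle D_Xu,D_Xu\rangle+\langle u,u\rangle\big).
\end{equation}
We now bound $Q+H$ from below in two ways. Both use the inequality
$$2\,\mathrm{Re}\langle x,Ky\rangle\leq\|K\|\big(\langle x,x\rangle+\langle y,y\rangle\big),$$
which holds for any adjointable operator $K$ between Hilbert modules.

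First, \eqref{eq:kosmann} gives $\nabla^X_{Y_M}=\Lie_Y+\mu(Y)-it|Y_M|^2$, that is,
$$t|Y_M|^2=i\nabla^X_{Y_M}-i\Lie_Y-i\mu(Y).$$
The field $Y_M$ and the endomorphism $\mu(Y)$ are bounded uniformly in $Y$. Therefore
\begin{equation}\label{eq:first}
t\,\langle u,|Y_M|^2u\rangle\leq H+CQ .
\end{equation}

Second, put $a_{jk}=\langle\nabla_{e_j}Y_M,e_k\rangle$. This tensor is antisymmetric, and $\sum a_{jk}^2=|\nabla Y_M|^2$. If $R$ is the curvature of $\nabla$, the curvature of $\nabla^X$ has components $R_{jk}-2it\,a_{jk}$. Contracting the second covariant derivative with $a$ gives
$$\sum_{j,k}a_{jk}(\nabla^X)^2_{e_j,e_k}=\frac12\sum_{j,k}a_{jk}R_{jk}-it\,|\nabla Y_M|^2 .$$
By the Leibniz rule, the left-hand side also equals
$$-(\nabla^X)^*J\,\nabla^X-\nabla^X_W ,$$
where $(J\omega)_j=\sum_ka_{jk}\omega_k$ for an $S$-valued $1$-form $\omega$, and $W=\sum_{j,k}(\nabla_{e_j}a)_{jk}\,e_k$. The tensors $J$, $W$ and $\sum a_{jk}R_{jk}$ do not depend on $t$, and they are bounded uniformly in $Y$. Apply both expressions to $u$ and take the scalar product with $u$. This gives
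\begin{equation}\label{eq:second}
t\,\langle u,|\nabla Y_M|^2u\rangle\leq CQ .
\end{equation}

A Killing field on a connected manifold is determined by its value and its covariant derivative at one point. The field $Y_M$ is not identically zero on any fiber. Hence the function $|Y_M|^2+|\nabla Y_M|^2$ is positive on the compact set $M\times\{|Y|=1\}$. Let $\varepsilon>0$ be its minimum. Adding \eqref{eq:first} and \eqref{eq:second}, we find $\varepsilon t\langle u,u\rangle\leq C(Q+H)$. Now \eqref{eq:QH} finishes the proof.
\end{proof}

\subsection{The multiplicity class}

\begin{prop}\label{prop:cycle}
Let $\Omega\subset\ft$ be closed. Let $\Lambda$ be a set of weights such that $\lambda(X)\geq0$ for all $\lambda\in\Lambda$ and $X\in\Omega$. Then the family $(D_X)_{X\in\Omega}$, acting on $C_0(\Omega,\E_\Lambda)$, is an unbounded Kasparov cycle for the complex $C^*$-algebras $C(M/T)$ and $A\otimes C_0(\Omega)$. It commutes with $\Cl_n$.
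\end{prop}

\begin{proof}
Each $D_X$ is regular and selfadjoint with compact resolvent, and it commutes with the projections onto the weight spaces. So it restricts to a regular selfadjoint operator with compact resolvent on $\E_\Lambda$. The finite sums of smooth sections with weights in $\Lambda$ form a core for this restriction. By Proposition \ref{prop:estimate},
$$\big\|(D_X\pm i)^{-1}|_{\E_\Lambda}\big\|\leq(\delta|X|)^{-1/2},\qquad X\in\Omega\setminus\{0\}.$$
The resolvents are norm continuous in $X$, because $\|D_X-D_{X'}\|\leq C|X-X'|$. They therefore define elements of
$$C_0\big(\Omega,\mathcal K(\E_\Lambda)\big)=\mathcal K\big(C_0(\Omega,\E_\Lambda)\big).$$
These two elements are adjoint to each other. They have dense range, since the range contains $f\otimes u$ for $f\in C_c(\Omega)$ and $u$ in the core. So they are the resolvents of a regular selfadjoint operator, which acts at $X$ as $D_X$.

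Finally, let $f$ be a smooth invariant function on $M$. Then $[D_X,f]$ is Clifford multiplication by the vertical gradient of $f$. This is bounded and independent of $X$. Such functions are dense in $C(M/T)$.
\end{proof}

Let $\ft^\sigma$ denote $\ft$ with the involution $X\mapsto-X$. Thus $C_0(\ft^\sigma)$ has the conjugation $\bar f(X)=\overline{f(-X)}$. We apply Proposition \ref{prop:cycle} with $\Omega=\ft$ and $\Lambda=\{0\}$. The resulting cycle commutes with the conjugation $\bar u(X)=\overline{u(-X)}$, so it is Real. Let $\beta\in\KKR_r(\CC,C_0(\ft^\sigma))$ be the Bott element of Theorem \ref{thm:bott}.

\begin{defi}\label{def:tau}
The \emph{Real K-multiplicity} of the trivial representation is the class
$$\mathbf m=\big[C_0(\ft,\E_0),(D_X)_{X\in\ft}\big]\in\KKR_n\big(C(M/T),A\otimes C_0(\ft^\sigma)\big).$$
The \emph{transverse class} is the unique $\tau\in\KKR_{n-r}(C(M/T),A)$ such that $\mathbf m=\tau\otimes\beta$.
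\end{defi}

\begin{remark}
It is essential to pass to a multiplicity. Let the circle act on itself, with its non-bounding spin structure. Then $D_X^2=(\lambda+X)^2$ on $\E_\lambda$ for each $\lambda\in\Z$. So on the whole module $\E$ the operator $D_X$ has a kernel for arbitrarily large $X$.
\end{remark}

\section{The properties of the transverse class}\label{sec:prop}

\subsection{The divisibility theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The class $\varpi_*[D]$ is represented by $(\E,D)$, with the left action restricted to $C(M/T)$. Choose $Y\in\ft$ such that $\lambda(Y)\neq0$ for every non-zero weight $\lambda$. Let $\E_>$ and $\E_<$ be the sums of the $\E_\lambda$ with $\lambda(Y)>0$ and $\lambda(Y)<0$. They are exchanged by the conjugation. So we have a decomposition into Real cycles
$$\varpi_*[D]=[\E_0,D]+[\E_>\oplus\E_<,D].$$

Consider the family $D_{tY}\oplus D_{-tY}$, $t\geq0$, on $\E_>\oplus\E_<$. By Proposition \ref{prop:cycle}, applied to the two half-lines $\pm[0,\infty)Y$, it is a Kasparov cycle over $A\otimes C_0([0,\infty))$. For each $t$ it commutes with the conjugation. So it is a Real cycle for the trivial involution of $[0,\infty)$. The Real algebra $C_0([0,\infty))$ is contractible, so the class of this cycle is zero. Evaluating at $t=0$ gives
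$$[\E_>\oplus\E_<,D]=0 .$$

The remaining class $[\E_0,D]$ is the image of $\mathbf m$ under the evaluation at $X=0$, which is a Real homomorphism $\mathrm{ev}:C_0(\ft^\sigma)\to\CC$. By Theorem \ref{thm:bott},
$$\varpi_*[D]=\mathrm{ev}_*(\tau\otimes\beta)=\tau\otimes\mathrm{ev}_*\beta=\eta^r\,\tau .$$
The last assertion of the theorem follows from $2\eta=0$ and $\eta^3=0$.
\end{proof}

\subsection{Invariant metrics}

\begin{prop}\label{prop:metric}
The class $\tau$ does not depend on the invariant metric. If some $T$-invariant metric on $T^VM$ has positive scalar curvature along the fibers, then the image of $\tau$ in $\KKR_{n-r}(\CC,A)$ is zero.
\end{prop}

\begin{proof}
The segment between two invariant metrics is an invariant vertical metric for $M\times[0,1]\to B\times[0,1]$. The cycle of Definition \ref{def:tau} for this bundle is a homotopy between the two cycles.

Suppose that $\kappa>0$. Proposition \ref{prop:weitz} gives $D_X^2\geq\frac14\min\kappa$ on $\E_0$, for all $X\in\ft$. So the operator defining $\mathbf m$ is invertible, and its index vanishes.
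\end{proof}

\subsection{The case of free actions}

Let $M\to N$ be a principal $T$-bundle, where $N\to B$ is a bundle of closed spin manifolds. A connection gives a splitting $T^VM=\varpi^*T^VN\oplus\ft$. We call the resulting spin structure on $T^VM$ the \emph{induced} one. In this subsection $\Gamma$ is trivial.

\begin{prop}\label{prop:free}
For the induced spin structure, $\tau$ is the class $[D_N]$ of the Dirac family of $N$. In particular, when $B$ is a point,
$$\alpha(M)=\eta^r\,\alpha(N).$$
\end{prop}

\begin{proof}
Use the metric for which the splitting is orthogonal, which comes from $N$ on the first summand and is the given scalar product on $\ft$. Then $S=\varpi^*S_N\hot\Cl_r$ and $\E_0=\E_N\hot\Cl_r$. The Levi-Civita connection differs from $\varpi^*\nabla^N\oplus d$ by an invariant tensor. For the latter connection, invariant sections are parallel along the orbits. So on $\E_0$ we have
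$$D_X=D_N\hot1+1\hot i\,c(X)+K,$$
where $K$ is a bundle endomorphism which does not depend on $X$. It is selfadjoint, odd, Real and $\Cl_n$-linear, because $D$ and $D_N\hot1$ are. Removing the bounded term $K$ does not change the class, and what remains represents $[D_N]\otimes\beta$. The formula for $\alpha(M)$ now follows from Theorem \ref{thm:A}.
\end{proof}

\begin{remark}
For a free action the horizontal Dirac operators form a $T$-transversally elliptic family. Proposition \ref{prop:free} says that the index of $\tau$ is the real form of its K-multiplicity at the trivial representation, in the sense of \cite{Ba1}. The class $\tau$ remains defined when the dimension of the orbits varies and there is no horizontal spinor bundle.
\end{remark}

\section{Degree of symmetry and scalar curvature}\label{sec:appl}

In this section $B$ is a point. If $\Gamma=\pi_1(M)$, the image of $[D]$ in $\KKR_n(\CC,C^*\Gamma)$ is the Rosenberg index of $M$; see \cite{RS}.

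\begin{cor}\label{cor:index}
Let a torus $T$ of dimension $r$ act effectively on a closed connected spin manifold $M$ of dimension $n$.
\begin{enumerate}
\item We have $\alpha(M)\in\eta^r\,\KO_{n-r}$.
\item If the kernel of $\pi_1(T)\to\pi_1(M)$ has rank $s$, then the Rosenberg index of $M$ is divisible by $\eta^s$. In particular it vanishes if $s\geq3$.
\end{enumerate}
\end{cor}

\begin{proof}
For the first part, take $\Gamma$ trivial in Theorem \ref{thm:A} and map $M/T$ to a point. For the second, the kernel spans the Lie algebra of a subtorus $T'$ of dimension $s$, and $\pi_1(T')$ has finite image in $\pi_1(M)$. If $s\geq 1$, apply Theorem \ref{thm:A} to $T'$ and the universal covering.
\end{proof}

\begin{proof}[Proof of the bounds in Theorem \ref{thm:B}]
Let a compact connected Lie group act effectively on $M$. Since $\alpha(M)\neq0$, Theorem \ref{thm:LYH} shows that the group is a torus, say of dimension $r$. Corollary \ref{cor:index} gives $\eta^r\KO_{n-r}\neq0$, so $r\leq2$. If $n\equiv1\pmod 8$, then $\KO_{n-2}=0$, so $r\leq1$.
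\end{proof}

\begin{cor}
Every closed connected spin manifold of dimension $8k+1$ or $8k+2$, $k\geq1$, is homeomorphic to a smooth manifold whose degree of symmetry is at most $2$.
\end{cor}

\begin{proof}
Let $\Sigma$ be a homotopy sphere of the same dimension with $\alpha(\Sigma)\neq0$. One of the homeomorphic manifolds $M$ and $M\#\Sigma$ has non-zero $\alpha$-invariant.
\end{proof}

The next result uses the vanishing in the K-homology of $M/T$, and not only that of the index.

\begin{thm}\label{thm:psc}
Let a torus $T$ of dimension at least $3$ act effectively on a closed connected spin manifold $M$ of dimension $n\geq5$. Suppose that the universal covering of $M$ is the pull-back of a Galois covering of $M/T$. Then $M$ has a metric of positive scalar curvature.
\end{thm}

\begin{proof}
The orbit space $Z=M/T$ is a finite complex \cite{Illman}, of dimension less than $n$. By Theorem \ref{thm:A} and Theorem \ref{thm:khom}, the image of $\varpi_*[M]_{\ko}\in\ko_n(Z)$ in $\KO_n(Z)$ is zero.

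The map $\ko_n(Z)\to\KO_n(Z)$ is injective. Indeed, the cofiber $F$ of the map of spectra $\ko\to\KO$ has homotopy groups only in negative degrees. So the Atiyah--Hirzebruch spectral sequence builds $F_{n+1}(Z)$ from homology groups of $Z$ in degrees greater than $n+1$, and these vanish.

Thus $\varpi_*[M]_{\ko}=0$. By hypothesis, the classifying map $f:M\to B\pi_1(M)$ factors through $\varpi$ up to homotopy. Hence $f_*[M]_{\ko}=0$, and Theorem \ref{thm:SJ} provides the metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
1. Let a compact connected Lie group of dimension at least $3$ act effectively. If it is not abelian, use Theorem \ref{thm:LYH}. If $M$ is not spin, use the first part of Theorem \ref{thm:SJ}. In the remaining case Theorem \ref{thm:psc} applies.

2. Put $\Gamma=\pi_1(M)$. As in the proof of Lemma \ref{lem:lift}, the torus $T$ itself acts on the universal covering $\widetilde M$ and commutes with $\Gamma$. Since $T$ is compact, $\Gamma$ acts properly on $\widetilde M/T$. Its stabilizers are finite, hence trivial. So $\widetilde M/T\to M/T$ is a Galois covering with group $\Gamma$, and its pull-back to $M$ is $\widetilde M$. Theorem \ref{thm:psc} applies again.
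\end{proof}

\begin{remark}
Unlike in the non-abelian case, the metric cannot always be chosen invariant. Take a principal $T^3$-bundle over a K3 surface whose Euler classes span a direct summand of rank $3$ in $H^2(\mathrm{K3};\Z)$. Its total space is simply connected, so it has a metric of positive scalar curvature. By Propositions \ref{prop:metric} and \ref{prop:free}, it has no invariant one. Examples of this type are due to B\'erard Bergery \cite{BB}.
\end{remark}

\section{Homotopy spheres for which the bounds are attained}\label{sec:sharp}

Fix $k\geq1$. Schultz \cite{Schultz} found circle actions on homotopy $(8k+1)$-spheres with non-zero $\alpha$-invariant. We need such an action with a fixed point, so we give a construction, using the surgery method of Browder and Petrie \cite{BP}. The step to dimension $8k+2$ is an equivariant form of Bredon's construction \cite{Bredon}.

Let $N=\CP^3\times D^{8k-6}$. Its double is the spin manifold $\hat N=\CP^3\times S^{8k-6}$.

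\begin{prop}\label{prop:fake}
There are a compact manifold $N'$ and a homotopy equivalence $h:N'\to N$, which is a diffeomorphism on the boundary, such that the closed manifold $\hat N'=N'\cup_\partial(-N)$ has odd $\hat A$-genus.
\end{prop}

\begin{proof}
Let $Z=N/\partial N$. We regard classes on $Z$ as classes on $\hat N$ by collapsing one half of the double. Let $x\in H^2(\CP^3)$ and $s\in H^{8k-6}(S^{8k-6})$ be the generators.

We recall what simply connected surgery \cite{Browder} provides. Let $\xi\in\widetilde{\KO}(Z)$ be stably fiber homotopy trivial. There is a normal map $h:N'\to N$ of degree one, which is a diffeomorphism on the boundary, such that the stable tangent bundle of $\hat N'$ is the pull-back of $T\hat N+\xi$. Consequently
\begin{equation}\label{eq:numbers}
\hat A(\hat N')=\big\langle\hat A(\hat N)\hat A(\xi),[\hat N]\big\rangle,\qquad \sign(\hat N')=\big\langle L(\hat N)L(\xi),[\hat N]\big\rangle ,
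\end{equation}
where on the right $\hat A$ and $L$ denote total characteristic classes. The surgery obstruction is $\sign(\hat N')/8$. If it vanishes, $h$ can be taken to be a homotopy equivalence. So we must find $\xi$ for which the first number in \eqref{eq:numbers} is odd and the second is zero.

Since $p_1(\CP^3)=4x^2$, the total classes of $\hat N$ are $\hat A(\hat N)=1-x^2/6$ and $L(\hat N)=1+4x^2/3$. Let $\ph_j$ be the component of degree $4j$ of the Chern character of the complexification. Since $s^2=0$, multiplicative classes of $\xi$ are linear in the $\ph_j(\xi)$. With $B_{2j}$ the Bernoulli numbers,
\begin{align*}
\hat A(\xi)&=1-\sum_{j\geq1}\frac{B_{2j}}{4j}\ph_j(\xi),\\
L(\xi)&=1+\sum_{j\geq1}2^{2j+1}(2^{2j-1}-1)\frac{B_{2j}}{4j}\ph_j(\xi).
\end{align*}

The group $\widetilde{\KO}(Z)$ is finitely generated. By the Adams conjecture, proved in \cite{Quillen}, there is an integer $e$ such that $\xi=3^e(\psi^3-1)y$ is stably fiber homotopy trivial for every $y\in\widetilde{\KO}(Z)$. We have $\ph_j(\xi)=3^e(9^j-1)\ph_j(y)$. Put
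$$u_j=3^e(9^j-1)\frac{B_{2j}}{4j}.$$
This is a $2$-adic unit, because $v_2(9^j-1)=3+v_2(j)$ and, by von Staudt's theorem, $v_2(B_{2j})=-1$. Write $\ph(y)=y'sx+y''sx^3$. The two numbers in \eqref{eq:numbers} become the following additive functions of $y$:
\begin{align*}
a(y)&=-u_{2k}\,y''+\tfrac16u_{2k-1}\,y',\\
\ell(y)&=2^{4k+1}\Big((2^{4k-1}-1)\,u_{2k}\,y''+\tfrac13(2^{4k-3}-1)\,u_{2k-1}\,y'\Big).
\end{align*}

We use two elements of $\widetilde{\KO}(Z)$. Let $y_1$ be the pull-back of a generator of $\widetilde{\KO}(S^{8k})$ under the collapse onto the top cell. With a suitable choice of sign, $(y_1',y_1'')=(0,1)$. Let $y_2$ be the realification of the product of the Hopf line bundle with the Bott class of $S^{8k-6}$. Conjugation changes the sign of this Bott class, because $4k-3$ is odd. So $\ph(y_2)=s(e^x-e^{-x})$, that is, $(y_2',y_2'')=(2,\frac13)$.

The number $a(y_1)=-u_{2k}$ is a $2$-adic unit, while $a(y_2)=(u_{2k-1}-u_{2k})/3$ is divisible by $2$. The numbers $\ell(y_1)$ and $\ell(y_2)$ are integers, being signatures, and the formula shows that both have $2$-adic valuation $4k+1$. So $\ell(y_i)=2^{4k+1}m_i$ with $m_1$ and $m_2$ odd. For $y=m_2y_1-m_1y_2$ we get $\ell(y)=0$, and $a(y)$ is a $2$-adic unit. The manifold $\hat N'$ obtained from this $y$ is homotopy equivalent to $\hat N$. It is therefore spin, and $\hat A(\hat N')=a(y)$ is an odd integer.
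\end{proof}

\begin{prop}\label{prop:circle}
There is a homotopy sphere $\Sigma$ of dimension $8k+1$ with $\alpha(\Sigma)\neq0$ which carries an effective circle action with a fixed point.
\end{prop}

\begin{proof}
Let the circle act on the unit sphere of $\CC^4\oplus\R^{8k-6}$ by scalar multiplication on $\CC^4$. Equivariantly,
$$S^{8k+1}=E\cup_\partial F,\qquad E=S^7\times D^{8k-6},\qquad F=D^8\times S^{8k-7},$$
and $E$ is a principal circle bundle over $N$. With $h$ as in Proposition \ref{prop:fake}, put $E'=h^*E$. The map $E'\to E$ is a homotopy equivalence, and an equivariant diffeomorphism on the boundary. Hence $\Sigma=E'\cup_\partial F$ is a homotopy sphere. It has an effective circle action with fixed set $\{0\}\times S^{8k-7}$.

The closed manifold $\hat E=E'\cup_\partial(-E)$ is a principal circle bundle over the spin manifold $\hat N'$. Give it the induced spin structure. In dimension $8k$ the invariant $\alpha$ is the $\hat A$-genus, and multiplication by $\eta$ maps $\KO_{8k}=\Z$ onto $\KO_{8k+1}=\Z/2$. By Proposition \ref{prop:free},
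$$\alpha(\hat E)=\eta\,\alpha(\hat N')\neq0 .$$
The spin structure of $\hat E$ restricts to spin structures on $E'$ and $E$ which agree on the common boundary. The structure on this boundary extends over $F$, because $F$ is spin and $H^1(F;\Z/2)\to H^1(\partial F;\Z/2)$ is bijective. Cutting and pasting gives
$$[\Sigma]-[S^{8k+1}]=[\hat E]$$
in the spin bordism group. So $\alpha(\Sigma)\neq0$.
\end{proof}

\begin{prop}\label{prop:torus}
There is a homotopy sphere $\Sigma'$ of dimension $8k+2$ with $\alpha(\Sigma')\neq0$ which carries an effective action of $S^1\times S^1$.
\end{prop}

\begin{proof}
Let $\Sigma$ be as in Proposition \ref{prop:circle}. Choose an invariant disc $\Delta$ around a fixed point $m$, and identify it with the unit disc of the tangent representation $\CC^4\oplus\R^{8k-7}$. For $z\in S^1$, let $\rho(z)$ multiply the first complex coordinate by $z$. The loop $\rho$ commutes with the tangent representation and generates $\pi_1(\mathrm{SO}(8k+1))$. Put
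$$\Sigma'=\big((\Sigma\setminus\operatorname{int}\Delta)\times S^1\big)\cup\big(\partial\Delta\times D^2\big),$$
where a boundary point $(v,z)$ of the second piece is glued to the point $(\rho(z)v,z)$ of the first. The space $\Sigma\setminus\operatorname{int}\Delta$ is contractible. So the theorems of van Kampen and Mayer--Vietoris show that $\Sigma'$ is a homotopy sphere.

Let $(g,t)\in S^1\times S^1$ act by $(w,z)\mapsto(gw,tz)$ on the first piece, and by $(v,z)\mapsto(g\rho(t)^{-1}v,tz)$ on the second. These actions are compatible with the gluing, and the resulting action on $\Sigma'$ is effective.

The manifold $\Sigma'$ is obtained from $\Sigma\times S^1$ by surgery on $\{m\}\times S^1$, with the product framing twisted by $\rho$. Give the factor $S^1$ its non-bounding spin structure, for which $\alpha(S^1)=\eta$. Through the twisted framing, the circle $\{m\}\times S^1$ receives the bounding spin structure. So the trace of the surgery is a spin bordism, and
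$$\alpha(\Sigma')=\alpha(\Sigma\times S^1)=\eta\,\alpha(\Sigma).$$
This is non-zero, because multiplication by $\eta$ is an isomorphism from $\KO_{8k+1}$ to $\KO_{8k+2}$.
\end{proof}

Propositions \ref{prop:circle} and \ref{prop:torus} complete the proof of Theorem \ref{thm:B}.

\appendix
\section{Some results on Real K-theory and scalar curvature}\label{app}

We collect here the classical statements used above.

For Real $C^*$-algebras $A_1$ and $A_2$, we write $\KKR_n(A_1,A_2)$ for Kasparov's group \cite{Kasparov}. It is described by Real graded cycles with a graded right action of $\Cl_n$ that commutes with the operator and with both algebras. The indexing is such that $\KKR_n(\CC,\CC)=\KO_n$. For $n\equiv0,1,\dots,7\pmod 8$ these groups are
$$\Z,\quad\Z/2,\quad\Z/2,\quad0,\quad\Z,\quad0,\quad0,\quad0 .$$
The generator $\eta$ of $\KO_1$ is the class of the module $\Cl_1\otimes\CC$ with the zero operator. Multiplying a generator of $\KO_{8k}$ by $\eta$ and by $\eta^2$ gives the generators of $\KO_{8k+1}$ and $\KO_{8k+2}$ \cite{ABS}.

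Unbounded cycles define classes through the bounded transform \cite{BJ}. The class is unchanged by a bounded selfadjoint perturbation which has the same symmetries as the operator. The exterior product of two such cycles is represented by $D_1\hot1+1\hot D_2$.

\begin{thm}[Real Bott periodicity \cite{At66,Kasparov}]\label{thm:bott}
Let $\ft$ be an oriented Euclidean space of dimension $r$. The module $C_0(\ft^\sigma)\otimes_\R\Cl_r$, with the operator given at $X$ by $i\,c(X)$, defines an invertible element $\beta\in\KKR_r(\CC,C_0(\ft^\sigma))$. So the exterior product with $\beta$ is an isomorphism
$$\KKR_{n-r}(A_1,A_2)\longrightarrow\KKR_n\big(A_1,A_2\otimes C_0(\ft^\sigma)\big).$$
The evaluation of $\beta$ at the origin is $[\Cl_r\otimes\CC,0]=\eta^r$.
\end{thm}

We write $\ko$ for the connective cover of the spectrum $\KO$. A closed spin manifold $M$ of dimension $n$ has an Atiyah--Bott--Shapiro fundamental class $[M]_{\ko}\in\ko_n(M)$.

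\begin{thm}[\cite{Kasparov,BHS}; see also \cite{LM,RS}]\label{thm:khom}
For finite complexes $Z$ there is a natural isomorphism $\KKR_n(C(Z),\CC)\cong\KO_n(Z)$. For a closed spin manifold $M$, it takes $[D]$ to the image of $[M]_{\ko}$ in $\KO_n(M)$. The index $\alpha$ is a ring homomorphism from the spin bordism ring to $\KO_*$.
\end{thm}

\begin{thm}[\cite{LY,Hitchin}]\label{thm:LYH}
A closed connected manifold with an effective action of a compact connected non-abelian Lie group has a metric of positive scalar curvature. A closed spin manifold $M$ with such a metric satisfies $\alpha(M)=0$.
\end{thm}

\begin{thm}\label{thm:SJ}
Let $M$ be a closed connected manifold of dimension $n\geq5$.
\begin{enumerate}
\item \textup{(Gromov--Lawson \cite{GL}.)} If $M$ is simply connected and not spin, then it has a metric of positive scalar curvature.
\item \textup{(Stolz and Jung; see \cite{RS}, and \cite{St92,St94,Fuhring} for the proof.)} Suppose that $M$ is spin, and let $f:M\to B\pi_1(M)$ classify the universal covering. If $f_*[M]_{\ko}=0$ in $\ko_n(B\pi_1(M))$, then $M$ has a metric of positive scalar curvature.
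\end{enumerate}
\end{thm}

\end{document}
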